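\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\bth}{\boldsymbol{\theta}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Optimal inequalities for weighted exponents]{Optimal Jarn\'ik and Dyson inequalities for Diophantine approximation with weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Marnat and Moshchevitin solved Jarn\'ik's problem of finding the optimal inequality between the ordinary and the uniform exponent of approximation to a real vector. We solve this problem for approximation with weights. For all weights and in every dimension, we determine the joint spectrum of the two exponents, both for simultaneous approximation and for one linear form. We also determine the joint spectrum of the ordinary weighted exponents of an $m\times n$ matrix and its transpose. It turns out that German's weighted version of Dyson's inequality is not optimal in general, and that it becomes optimal once it is applied to suitable submatrices as well. The extremal vectors come from sequences of lattice bases with prescribed minors, and the extremal matrices from a first moment estimate.
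\end{abstract}

\maketitle

{\footnotesize Math Subject Classification 2020: 11J13, 11H60, 11J83}

\section{Introduction: Weighted exponents and their spectra}\label{intro}

Fix positive integers $m,n$ and weights
\[
\sigma_1\ge\cdots\ge\sigma_m>0,\qquad \rho_1\ge\cdots\ge\rho_n>0,\qquad \sum_{k=1}^m\sigma_k=\sum_{j=1}^n\rho_j=1.
\]
For a real $m\times n$ matrix $A$ consider the system
\begin{equation}\label{eq:sys}
|q_j|\le e^{\rho_jt}\quad(1\le j\le n),\qquad \Vert (A\bq)_k\Vert\le e^{-\gamma\sigma_kt}\quad(1\le k\le m)
\end{equation}
in $\bq\in\Z^n\setminus\{\mathbf 0\}$, where $\Vert.\Vert$ is the distance to the nearest integer. The ordinary exponent $\omega(A)$ is the supremum of those $\gamma$ for which \eqref{eq:sys} is solvable for some arbitrarily large $t$. Asking for solvability for all large $t$ gives the uniform exponent $\widehat\omega(A)$. For the transpose $A^T$ the two sets of weights change roles. By Minkowski's Theorem $1\le\widehat\omega(A)\le\omega(A)\le\infty$.

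For a column $\bxi\in\R^m$, the exponents of simultaneous approximation and those of the associated linear form are
\[
\lambda(\bxi)=\omega(\bxi),\quad \widehat\lambda(\bxi)=\widehat\omega(\bxi),\qquad\qquad w(\bxi)=\omega(\bxi^T),\quad \widehat w(\bxi)=\widehat\omega(\bxi^T).
\]
We call $\bxi$ totally irrational if $1,\xi_1,\ldots,\xi_m$ are linearly independent over $\mathbb Q$. The set of values taken by a tuple of exponents is its spectrum.

For equal weights the following is known. Jarn\'ik~\cite{jarnik} discovered that a large uniform exponent forces an even larger ordinary one. His bounds are optimal for vectors in $\R^2$. The optimal bounds in $\R^m$ were conjectured by Schmidt and Summerer~\cite{ss} and proved by Marnat and Moshchevitin~\cite{mm}, see also Nguyen, Po\"els and Roy~\cite{npr}. In our normalization they state that totally irrational vectors satisfy
\begin{equation}\label{eq:mm}
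\frac1m\sum_{j=0}^{m-1}\Big(\frac{\widehat\lambda}{\lambda}\Big)^j\le\frac1{\widehat\lambda},\qquad\qquad \widehat w\le\frac1m\sum_{j=0}^{m-1}\Big(\frac{w}{\widehat w}\Big)^j.
\end{equation}
The exponents $\omega(A)$ and $\omega(A^T)$ are linked by the transference inequalities of Khintchine~\cite{khin} and Dyson~\cite{dyson}. Jarn\'ik~\cite{jarnik2} showed that Khintchine's are optimal. For equal weights, such questions can now be translated into combinatorial ones by the theorems of Roy~\cite{roy} and of Das, Fishman, Simmons and Urba\'nski~\cite{dfsu}.

Much less is known for general weights. Improving on Chow, Ghosh, Guan, Marnat and Simmons~\cite{cggms}, German~\cite[Theorem~1]{german} proved that every matrix satisfies
\begin{equation}\label{eq:german}
\omega(A^T)\ge\frac{\rho_n(1-\sigma_m)+\sigma_m\,\omega(A)}{\rho_n+(1-\rho_n)\sigma_m\,\omega(A)}.
\end{equation}
The right hand side is read as a limit if $\omega(A)=\infty$, and the case $m=n=1$ is trivial. He also proved transference inequalities for uniform exponents. For vectors in $\R^2$ with large $\widehat w$ these are sharp, by a construction of Marnat~\cite{marnat}. For totally irrational $\bxi$ one has $\widehat\lambda\le1/\sigma_1$, see~\cite[Proposition~1]{german}. Kleinbock, Moshchevitin and Weiss~\cite{kmw} found such vectors with $\widehat\lambda\ge1/(1-\sigma_m)$, and a result of Datta and Tamam~\cite{dt} shows that $1/\sigma_1$ is attained. Recently Roy~\cite{roy2} computed the weighted exponents of points attached to certain extremal numbers. A survey is given in~\cite{survey}. For unequal weights the following seems to have remained open, even for vectors in $\R^2$.

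\begin{problem}\label{prob}
Determine the spectra of $(\widehat\lambda,\lambda)$ and $(\widehat w,w)$ on totally irrational vectors, and the spectrum of $(\omega(A),\omega(A^T))$.
\end{problem}

One difficulty is that for unequal weights the boxes in \eqref{eq:sys} form a two-parameter family even after scaling. Thus the exponents are in general not encoded by the successive minima along one fixed flow, which is the setting of~\cite{roy,dfsu} and of the weighted theories of Schmidt~\cite{schmidt} and Solan~\cite{solan}.

\section{New results}

We solve Problem~\ref{prob} for all weights and all dimensions. We use the conventions $\alpha/\infty=0$, $\alpha/0=\infty$ and $0^0=1$.

\begin{theorem}\label{thm1}
Let $m\ge2$ and $1\le\alpha\le\beta\le\infty$. There is a totally irrational $\bxi\in\R^m$ with $\widehat\lambda(\bxi)=\alpha$ and $\lambda(\bxi)=\beta$ if and only if $\alpha<\infty$ and
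\begin{equation}\label{eq:sim}
\sum_{j=1}^k\sigma_j\Big(\frac\alpha\beta\Big)^{k-j}\le\frac1\alpha,\qquad 1\le k\le m.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $m\ge2$ and $1\le\alpha\le\beta\le\infty$. There is a totally irrational $\bxi\in\R^m$ with $\widehat w(\bxi)=\alpha$ and $w(\bxi)=\beta$ if and only if $\beta=\infty$ or
\begin{equation}\label{eq:lin}
\alpha\le\sum_{j=1}^m\sigma_j\Big(\frac\beta\alpha\Big)^{m-j}.
\end{equation}
\end{theorem}

For equal weights only $k=m$ matters in \eqref{eq:sim}, and we obtain a short self-contained proof of \eqref{eq:mm} and of its optimality. In general the conditions with $k<m$ are needed too, as the next claim illustrates.

\begin{corollary}
Let $m\ge2$. On totally irrational vectors, the spectrum of $\widehat\lambda$ is $[1,1/\sigma_1]$ and that of $\widehat w$ is $[1,\infty]$. The maximum $\widehat\lambda=1/\sigma_1$ occurs together with $\lambda=\beta$ if and only if $\beta\ge1/(\sigma_1-\sigma_2)$.
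\end{corollary}

The first claims follow by taking $\beta=\infty$. For $\alpha=1/\sigma_1$, the case $k=2$ of \eqref{eq:sim} reads $\sigma_2+1/\beta\le\sigma_1$, and it implies the cases $k>2$ by induction. So if $\sigma_1>\sigma_2$, the largest possible uniform exponent is compatible with a finite ordinary exponent. By \eqref{eq:mm} this never happens for equal weights.

We turn to transference. Put $\Sigma_k=\sigma_1+\cdots+\sigma_k$, with $\Sigma_0=0$, and
\[
F(\gamma)=\max_{1\le k\le m}F_k(\gamma),\qquad F_k(\gamma)=\frac{\rho_n\Sigma_{k-1}+\sigma_k\Sigma_k\,\gamma}{\rho_n+(1-\rho_n)\sigma_k\,\gamma}.
\]
These functions are increasing, and we define them at $\infty$ as limits. Let $F^*$ be defined like $F$, with $(m,\sigma)$ and $(n,\rho)$ interchanged.

\begin{theorem}\label{thm3}
Let $m,n\ge1$ and $\omega,\omega^*\in[1,\infty]$. There is a real $m\times n$ matrix $A$ with $\omega(A)=\omega$ and $\omega(A^T)=\omega^*$ if and only if
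\begin{equation}\label{eq:trans}
\omega^*\ge F(\omega)\qquad\text{and}\qquad\omega\ge F^*(\omega^*).
\end{equation}
The entries of $A$ can then be chosen algebraically independent.
\end{theorem}

German's bound \eqref{eq:german} is the term $F_m$. The other terms can be larger. For example, if $m=2$ and $n=1$, the optimal lower bound for $w$ in terms of $\lambda$ is
\[
w\ge\max\{\sigma_1+\sigma_2\lambda,\ \sigma_1^2\lambda\}.
\]
For the weights $(3/4,1/4)$ this improves on \eqref{eq:german} whenever $\lambda>12/5$. The inequalities \eqref{eq:trans} follow quickly by applying \eqref{eq:german} to submatrices. The main content of Theorem~\ref{thm3} is that there is no further restriction.

We do not determine the spectrum of $(\widehat\omega(A),\omega(A))$ when $m,n\ge2$, nor that of $(\widehat\omega(A),\widehat\omega(A^T))$.

We comment on the proofs. To obtain \eqref{eq:sim} and \eqref{eq:lin}, we select best approximations at the places where their span grows, as is done in~\cite{npr}. The arguments in~\cite{mm,npr} then use Schmidt's inequality for heights of subspaces. We use a single determinant instead, which keeps the coordinates apart. For the converse we build a sequence of bases of $\Z^{m+1}$ by exchanging one vector at a time, as in~\cite{roy}. Our bases are steered by prescribing their leading minors, and analyzed by the classical Neville elimination scheme. For Theorem~\ref{thm3} we insert a sparse sequence of good approximations and exclude unwanted ones by a measure estimate. Borel--Cantelli arguments have been used for the latter purpose before, see for instance~\cite{mosh}.

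\section{Best approximations and a determinant identity}\label{prelim}

For $\bq\in\Z^n\setminus\{\mathbf0\}$ let
\[
H(\bq)=\max_j\frac{\log|q_j|}{\rho_j},\qquad \ell(\bq)=\min_k\frac{-\log\Vert(A\bq)_k\Vert}{\sigma_k}.
\]
Then \eqref{eq:sys} means $H(\bq)\le t$ and $\ell(\bq)\ge\gamma t$. Suppose $A=\bxi$ or $A=\bxi^T$ with $\bxi$ totally irrational. Then $\ell$ is finite and unbounded, so there is a sequence $\bq_i$ of best approximations. This means that $t_i=H(\bq_i)$ and $\ell_i=\ell(\bq_i)$ increase strictly to infinity, and that $H(\bq)<t_{i+1}$ implies $\ell(\bq)\le\ell_i$. If $0<\alpha<\widehat\omega(A)$, and $\beta>\omega(A)$ or $\beta=\infty$, the definition of the exponents gives
\begin{equation}\label{eq:best}
\alpha t_{i+1}\le\ell_i\le\beta t_i\qquad\text{for all large } i.
\end{equation}

The next lemma will be used to compute the exponents of our examples.

\begin{lemma}\label{crit}
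Let $0<\alpha<\infty$, and let $(t_i)$ be any sequence increasing to infinity with $t_{i-1}/t_i\to\kappa\in[0,1]$. Assume that $A$ has the following properties.
\begin{itemize}
\item[(i)] There are vectors $\bq_i$ with $H(\bq_i)\le(1+o(1))t_i$ and $\ell(\bq_i)\ge(\alpha-o(1))t_{i+1}$.
\item[(ii)] For every $\varepsilon>0$ and all large $i$, no vector $\bq$ satisfies both $H(\bq)\le(1-\varepsilon)t_i$ and $\ell(\bq)\ge(\alpha+\varepsilon)t_i$.
\end{itemize}
Then $\widehat\omega(A)=\alpha$ and $\omega(A)=\alpha/\kappa$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon<1$. Using $\bq_i$ for $(1+\varepsilon)t_i\le t<(1+\varepsilon)t_{i+1}$ gives $\widehat\omega(A)\ge\alpha/(1+\varepsilon)$. The left endpoints give $\omega(A)\ge\alpha/((1+\varepsilon)\kappa)$. By (ii), the values $t=(1-\varepsilon)t_i$ give $\widehat\omega(A)\le(\alpha+\varepsilon)/(1-\varepsilon)$. Finally, if $t$ is large and $(1-\varepsilon)t_{i-1}<t\le(1-\varepsilon)t_i$, then $H(\bq)\le t$ implies $\ell(\bq)<(\alpha+\varepsilon)t_i$. Thus $\omega(A)\le(\alpha+\varepsilon)/((1-\varepsilon)\kappa)$. Let $\varepsilon\to0$.
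\end{proof}

We number the coordinates of $\R^{k+1}$ from $0$ to $k$. If $\by$ has coordinate $c(\by)\ne0$ at position $0$, define $\overline\by\in\R^k$ by $\by=c(\by)\,(1,\overline\by)$.

\begin{lemma}\label{det}
Let $\by_0,\ldots,\by_k$ and $\by_1',\ldots,\by_k'$ be vectors in $\R^{k+1}$ on which $c$ does not vanish. Assume that each $\by_r'$ lies in the span of $\by_0,\ldots,\by_{r-1}$. Then
\[
\det(\by_0,\ldots,\by_k)=c(\by_0)\cdots c(\by_k)\,\det(\overline\by_1-\overline\by_1',\ldots,\overline\by_k-\overline\by_k').
\]
\end{lemma}

\begin{proof}
Divide the column $\by_r$ by $c(\by_r)$. For $r=k,k-1,\ldots,1$ subtract from it the vector $(1,\overline\by_r')$, which is a combination of the preceding columns. Then expand along the top row.
\end{proof}

\section{Proof of the inequalities in Theorems~\ref{thm1} and~\ref{thm2}}

Let $\bxi$ be totally irrational. It suffices to prove \eqref{eq:sim} and \eqref{eq:lin} for all $\alpha,\beta$ as in \eqref{eq:best}, since we can then let them tend to the two exponents. The case $k=1$ of \eqref{eq:sim} will also show that $\widehat\lambda$ is finite.

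\subsection{Simultaneous approximation}

Put $\kappa=\alpha/\beta$ and
\begin{equation}\label{eq:S}
a_r=\alpha\sigma_r,\qquad S_0=0,\qquad S_r=a_r+\kappa S_{r-1}\quad(1\le r\le m).
\end{equation}
Then \eqref{eq:sim} says that all $S_r$ are at most $1$. Assume otherwise, and let $k$ be minimal with $S_k>1$.

Let $q_i=e^{t_i}$ be the best approximations, let $p_{i,j}$ be the integer nearest to $q_i\xi_j$, and put $\bx_i=(q_i,p_{i,1},\ldots,p_{i,k})$. By \eqref{eq:best}, for large $i$ the $j$-th coordinate of $\overline\bx_i-\overline\bx_{i-1}$ has absolute value at most
\begin{equation}\label{eq:diff}
\frac{e^{-\sigma_j\ell_i}}{q_i}+\frac{e^{-\sigma_j\ell_{i-1}}}{q_{i-1}}\le2\exp(-a_jt_i-t_{i-1}).
\end{equation}
Take a large index $i_0$. The span of the $\bx_i$ with $i\ge i_0$ is rational and contains $(1,\xi_1,\ldots,\xi_k)$, hence it is $\R^{k+1}$. Let $i_1<\cdots<i_k$ be the indices $i>i_0$ at which the span of $\bx_{i_0},\bx_{i_0+1},\ldots,\bx_i$ grows. Write $\tau_r=t_{i_r}$ and $\tau_r'=t_{i_r-1}$.

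Apply Lemma~\ref{det} with $\by_r=\bx_{i_r}$ and $\by_r'=\bx_{i_r-1}$. The left hand side is a non-zero integer. We expand the determinant on the right and use \eqref{eq:diff}. As the $a_r$ are non-increasing and the $\tau_r$ increase, we have $\sum a_{\pi(r)}\tau_r\ge\sum a_r\tau_r$ for every permutation $\pi$ of $\{1,\ldots,k\}$. Therefore
\begin{equation}\label{eq:tele}
0\le\tau_0+\sum_{r=1}^k\big((1-a_r)\tau_r-\tau_r'\big)+O(1).
\end{equation}
Clearly $\tau_r'\ge\tau_{r-1}$, and $\tau_r'\ge\kappa\tau_r$ by \eqref{eq:best}. Since $0\le S_{r-1}\le1$ for $r\le k$, it follows that $\tau_r'\ge(1-S_{r-1})\tau_{r-1}+S_{r-1}\kappa\tau_r$. This means
\[
(1-a_r)\tau_r-\tau_r'\le(1-S_r)\tau_r-(1-S_{r-1})\tau_{r-1}.
\]
Hence \eqref{eq:tele} gives $0\le(1-S_k)\tau_k+O(1)$, which is false for large $i_0$.

\subsection{One linear form}

We may assume $\beta<\infty$. Put $G=\beta/\alpha>1$ and
\[
a_r^*=\sigma_r/\alpha,\qquad S_0^*=0,\qquad S_r^*=a_r^*+GS_{r-1}^*\quad(1\le r\le m).
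\]
Then \eqref{eq:lin} says that $S_m^*\ge1$. Assume otherwise, so that $0\le S_r^*<1$ for all $r$.

Let $L(\bz)=z_0+z_1\xi_1+\cdots+z_m\xi_m$. Complete the best approximations to vectors $\bz_i\in\Z^{m+1}$ with $|L(\bz_i)|=e^{-\ell_i}$. For large $N$, the span $V$ of the $\bz_i$ with $i\ge N$ does not depend on $N$. Let $\dim V=k+1$. Then $k\ge1$, because $0\ne L(\bz_i)\to0$. As coordinates on $V$ take $L$ at position $0$, followed by $k$ suitable ones among $z_1,\ldots,z_m$. In these coordinates, the determinant of $k+1$ independent integer points of $V$ is bounded away from $0$. By \eqref{eq:best}, the coordinate of $\overline\bz_i-\overline\bz_{i+1}$ that belongs to $z_j$ has absolute value at most
\[
2\exp(\sigma_jt_{i+1}+\ell_{i+1})\le2\exp(a_j^*\ell_i+\ell_{i+1}).
\]

Given a large $N$, take $i_0$ such that $\bz_N,\ldots,\bz_{i_0}$ span $V$. Let $i_1>\cdots>i_k\ge N$ be the indices $i<i_0$ at which the span of $\bz_{i_0},\bz_{i_0-1},\ldots,\bz_i$ grows. Write $\tau_r=\ell_{i_r}$ and $\tau_r'=\ell_{i_r+1}$, and apply Lemma~\ref{det} with $\by_r=\bz_{i_r}$ and $\by_r'=\bz_{i_r+1}$. Now the $\tau_r$ are positive and decreasing, so $\sum a^*_{j_r}\tau_r\le\sum a_r^*\tau_r$ for any distinct $j_1,\ldots,j_k$. Therefore
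\[
0\le-\tau_0+\sum_{r=1}^k\big(\tau_r'-(1-a_r^*)\tau_r\big)+O(1).
\]
We have $\tau_r'\le\tau_{r-1}$, and $\tau_r'\le G\tau_r$ by \eqref{eq:best}. Thus $\tau_r'\le(1-S_{r-1}^*)\tau_{r-1}+S_{r-1}^*G\tau_r$, that is
\[
\tau_r'-(1-a_r^*)\tau_r\le(1-S_{r-1}^*)\tau_{r-1}-(1-S_r^*)\tau_r.
\]
Summation gives $0\le-(1-S_k^*)\tau_k+O(1)$, which is false for large $N$.

\section{Proof of existence in Theorems~\ref{thm1} and~\ref{thm2}}

Totally irrational vectors with $\widehat w=\infty$ exist for all weights~\cite[Corollary~1.4]{kmw}. So we assume $\alpha<\infty$ and put $\kappa=\alpha/\beta\in[0,1]$.

\subsection{Construction of a sequence of bases}\label{constr}

For $i\ge1$ let $t_i=i\kappa^{-i}$ if $\kappa>0$, and $t_i=i!$ if $\kappa=0$. Then
\[
t_{i-1}/t_i\to\kappa,\qquad t_{i+1}-t_i\ge1,\qquad\log i=o(t_i).
\]
We write $X\lesssim Y$ if $X\le e^{o(t_i)}Y$ as $i\to\infty$. The construction depends on numbers $\delta_1,\ldots,\delta_m\ge0$ and $b_1\ge\cdots\ge b_m>0$, to be specified later, which satisfy
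\begin{equation}\label{eq:adm}
\delta_1=b_1,\qquad\kappa\delta_{r-1}-\delta_r\le b_{r-1}-b_r\quad(2\le r\le m).
\end{equation}
Put $\Delta_r=\delta_{r+1}+\cdots+\delta_m$ for $0\le r\le m$.

We define vectors $\bx_i=(q_i,p_{i,1},\ldots,p_{i,m})\in\Z^{m+1}$ for $i\ge0$. For $i\ge m$ and $0\le r\le m$, let $D_r(i)$ be the determinant formed by the coordinates $0,\ldots,r$ of $\bx_{i-r},\ldots,\bx_i$. Start with $\bx_{m-r}=\mathbf e_r$, the standard basis vectors, so that $D_r(m)=\pm1$. For $i\ge m$ let
\begin{equation}\label{eq:rec}
\bx_{i+1}=\bx_{i-m}+\sum_{r=0}^{m-1}c_r\bx_{i-r}
\end{equation}
with integers $c_r=c_r(i)$. Whatever the $c_r$ are, any $m+1$ consecutive vectors form a basis of $\Z^{m+1}$, so $D_m(i)=\pm1$.

For $r<m$, the minor $D_r(i+1)$ equals $\pm c_rD_r(i)$ plus a quantity that does not depend on $c_0,\ldots,c_r$. Hence we can choose $c_{m-1},\ldots,c_0$, in this order, such that
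\[
e^{\Delta_rt_{i+1}}\le D_r(i+1)<e^{\Delta_rt_{i+1}}+|D_r(i)|,\qquad0\le r<m.
\]
In particular the minors never vanish, so the process continues. By induction,
\begin{equation}\label{eq:D}
e^{\Delta_rt_i}\le|D_r(i)|\le i\,e^{\Delta_rt_i},\qquad i>m,\quad0\le r\le m.
\end{equation}
Put $D_{-1}(i)=1$ and $P_r(i)=|D_r(i)/D_{r-1}(i)|$. Then
\begin{equation}\label{eq:P}
P_0(i)=q_i=e^{(\Delta_0+o(1))t_i},\qquad P_r(i)=e^{(-\delta_r+o(1))t_i}\quad(1\le r\le m).
\end{equation}

Let $V_r(i)$ be the span of $\bx_{i-r},\ldots,\bx_i$, with $V_{-1}(i)=\{\mathbf0\}$. Since $D_r(i)\ne0$, there is a unique $\bu_r(i)\in V_r(i)$ whose coordinates $0,\ldots,r$ are $0,\ldots,0,1$. Likewise there is a unique $\bv_r(i)\in\bx_{i-r}+V_{r-1}(i)$ whose coordinates $0,\ldots,r-1$ vanish. Replacing $\bx_{i-r}$ by $\bv_r(i)$ in $D_r(i)$ shows that
\begin{equation}\label{eq:v}
\bv_r(i)=\pm P_r(i)\,\bu_r(i).
\end{equation}

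\begin{lemma}\label{bases}
The coordinates of the vectors $\bu_r(i)$ satisfy
\begin{equation}\label{eq:u}
|\bu_r(i)_j|\lesssim e^{(b_r-b_j)t_i},\qquad1\le r\le j\le m.
\end{equation}
Moreover $\bx_i/q_i$ converges to $(1,\bxi)$ for a totally irrational $\bxi$, and
\begin{equation}\label{eq:err}
|q_i\xi_j-p_{i,j}|\le e^{(-b_j+o(1))t_{i+1}}\lesssim e^{-b_jt_i},\qquad1\le j\le m.
\end{equation}
\end{lemma}

\subsection{Proof of Lemma~\ref{bases}}

We claim that for $1\le r\le m$ and $i>m$,
\begin{equation}\label{eq:neville}
\bu_{r-1}(i)-\bu_{r-1}(i-1)=\pm\frac{P_r(i)}{P_{r-1}(i-1)}\,\bu_r(i).
\end{equation}
The left hand side lies in $V_r(i)$ and its coordinates $0,\ldots,r-1$ vanish, so it is a multiple of $\bu_r(i)$. To find the factor, we reduce modulo $V_{r-1}(i)$, which contains $V_{r-2}(i-1)$ but not $\bx_{i-r}$. By \eqref{eq:v},
\[
\bu_{r-1}(i)\equiv\mathbf0,\qquad\bu_{r-1}(i-1)\equiv\pm\frac{\bx_{i-r}}{P_{r-1}(i-1)},\qquad\bu_r(i)\equiv\pm\frac{\bx_{i-r}}{P_r(i)}.
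\]
This proves \eqref{eq:neville}.

We fix $j$ and prove \eqref{eq:u} by downward induction on $r$. It is trivial for $r=j$. Assume it holds for some $r\ge2$. By \eqref{eq:P} and \eqref{eq:adm},
\[
\frac{P_r(i)}{P_{r-1}(i-1)}\lesssim e^{(\kappa\delta_{r-1}-\delta_r)t_i}\le e^{(b_{r-1}-b_r)t_i}.
\]
So the $j$-th coordinate of \eqref{eq:neville} is $\lesssim e^{(b_{r-1}-b_j)t_i}$ in absolute value. Up to a constant, $\bu_{r-1}(i)_j$ is the sum of these differences over the indices $m+1,\ldots,i$. Since $b_{r-1}-b_j\ge0$ and $\log i=o(t_i)$, we obtain \eqref{eq:u} for $r-1$.

Now $\bu_0(i)=\bx_i/q_i$. By \eqref{eq:neville} for $r=1$, together with \eqref{eq:u} and $\delta_1=b_1$, we get
\[
\Big|\frac{p_{l,j}}{q_l}-\frac{p_{l-1,j}}{q_{l-1}}\Big|\le\frac{e^{(-b_j+o(1))t_l}}{q_{l-1}},\qquad l\to\infty.
\]
As $b_j>0$ and $t_{l+1}-t_l\ge1$, the limit $\bxi$ exists. By \eqref{eq:D} we have $q_i\le l\,q_{l-1}$ for $l>i>m$, so summation over $l>i$ yields \eqref{eq:err}.

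Finally let $\bz\in\Z^{m+1}$ be orthogonal to $(1,\bxi)$. By \eqref{eq:err} the integers $\bz\cdot\bx_i$ tend to $0$, so they vanish for large $i$. Then $\bz$ is orthogonal to a basis, hence $\bz=\mathbf0$.\qed

\subsection{Conclusion for Theorem~\ref{thm1}}

Define $a_r$ and $S_r$ by \eqref{eq:S}. By assumption all $S_r$ are at most $1$. We take $b_r=a_r$ and claim that there are $\delta_r$ satisfying \eqref{eq:adm} and
\begin{equation}\label{eq:choice}
0\le\delta_r\le a_r\quad(1\le r\le m),\qquad\delta_1+\cdots+\delta_m=1.
\end{equation}

Consider the convex set of all tuples that meet these requirements, except possibly the one on the sum. It contains $(a_1,\ldots,a_m)$, whose sum is $\alpha\ge1$. Next let $d_r=S_r-S_{r-1}$. Then $d_1=a_1$ and $d_r\le a_r$, and
\[
d_r=\kappa d_{r-1}-(a_{r-1}-a_r),\qquad2\le r\le m.
\]
It follows that the set also contains the tuple with entries $\max\{d_r,0\}$. The recursion shows that $d_{r-1}\le0$ implies $d_r\le0$. So the sum of this tuple is one of the $S_k$, and thus at most $1$. A convex combination of the two tuples proves the claim.

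Let $\bxi$ be given by Lemma~\ref{bases}. Since $\Delta_0=1$, condition (i) of Lemma~\ref{crit} for $A=\bxi$ follows from \eqref{eq:P} and \eqref{eq:err}. For (ii) it suffices to show that, given $\varepsilon>0$, for large $i$ no non-zero integer vector $\by=(q,p_1,\ldots,p_m)$ satisfies
\[
|q|\le e^{(1-\varepsilon)t_i},\qquad|q\xi_j-p_j|\le e^{-(a_j+\varepsilon)t_i}\quad(1\le j\le m).
\]
Assume there is one, and write $\by=\sum_{r=0}^m\eta_r\bu_r(i)$. Then $\eta_0=q$, and comparing $j$-th coordinates gives
\[
\eta_j+\sum_{r=1}^{j-1}\eta_r\bu_r(i)_j=(p_j-q\xi_j)+\frac q{q_i}(q_i\xi_j-p_{i,j}).
\]
By \eqref{eq:P} and \eqref{eq:err}, the right hand side is $\lesssim e^{-(a_j+\varepsilon)t_i}$ in absolute value. Using \eqref{eq:u} and induction on $j$, we get $|\eta_j|\lesssim e^{-(a_j+\varepsilon)t_i}$ for $1\le j\le m$. In view of \eqref{eq:P} and \eqref{eq:choice}, for large $i$ we conclude
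\[
|\eta_r|<P_r(i),\qquad0\le r\le m.
\]
Now let $r$ be minimal with $\by\in V_r(i)$. As $\bx_{i-m},\ldots,\bx_i$ is a basis of $\Z^{m+1}$, the vector $\by$ is congruent to a non-zero integer multiple of $\bx_{i-r}$ modulo $V_{r-1}(i)$. By \eqref{eq:v} this gives $|\eta_r|\ge P_r(i)$, a contradiction. Lemma~\ref{crit} yields $\widehat\lambda(\bxi)=\alpha$ and $\lambda(\bxi)=\beta$.\qed

\subsection{Conclusion for Theorem~\ref{thm2}}

The polynomial $\sum_j\sigma_jg^{m-j}$ equals $1$ at $g=1$ and tends to infinity with $g$. If $\kappa>0$, it is at least $\alpha$ at $g=1/\kappa$, by \eqref{eq:lin}. Hence there is $g\ge1$ with
\[
\kappa g\le1,\qquad\sum_{j=1}^m\sigma_jg^{m-j}=\alpha.
\]
Define
\[
\delta_r=\sigma_rg^{m-r},\qquad b_1=\delta_1,\qquad b_{r-1}-b_r=(\sigma_{r-1}-\sigma_r)g^{m-r}\quad(2\le r\le m).
\]
Then $\Delta_0=\alpha$, and \eqref{eq:adm} holds because $\kappa g\le1$. Moreover
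\begin{equation}\label{eq:b}
0\le b_r-b_j\le(\sigma_r-\sigma_j)g^{m-r-1},\qquad1\le r\le j\le m.
\end{equation}
Thus $\delta_r-(b_r-b_j)\ge\sigma_j$, and for $r=1$ this says $b_j\ge\sigma_j>0$. So Lemma~\ref{bases} applies and provides $\bxi$. From \eqref{eq:P}--\eqref{eq:err} we get
\begin{equation}\label{eq:polar}
|\bv_r(i)_j|\lesssim e^{-\sigma_jt_i},\qquad|q_i\xi_j-p_{i,j}|\lesssim e^{-\sigma_jt_i},\qquad1\le r,j\le m.
\end{equation}
We verify the conditions of Lemma~\ref{crit} for $A=\bxi^T$. With $L(\bz)=\bz\cdot(1,\bxi)$, we will use the identity
\begin{equation}\label{eq:pair}
q_iL(\bz)=\bz\cdot\bx_i+\sum_{j=1}^mz_j(q_i\xi_j-p_{i,j}).
\end{equation}

For (i), let $\bz_i\in\Z^{m+1}$ be orthogonal to $V_{m-1}(i)$ with $\bz_i\cdot\bx_{i-m}=1$. We claim that
\begin{equation}\label{eq:z}
|z_{i,r}|\lesssim e^{\sigma_rt_i},\qquad1\le r\le m.
\end{equation}
Since $\bz_i\cdot\bv_m(i)=1$, we have $|z_{i,m}|=1/P_m(i)\ne0$, which settles $r=m$. Let $r<m$ and assume \eqref{eq:z} for all larger indices. Put $l=i-(m-r-1)$. Then $V_r(l)\subseteq V_{m-1}(i)$, so $\bz_i\cdot\bu_r(l)=0$, that is
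\[
z_{i,r}=-\sum_{j>r}z_{i,j}\,\bu_r(l)_j.
\]
We have $t_l/t_i\to\kappa^{m-r-1}$. Hence \eqref{eq:u}, \eqref{eq:b} and $\kappa g\le1$ give $|\bu_r(l)_j|\lesssim e^{(\sigma_r-\sigma_j)t_i}$, and \eqref{eq:z} follows.

By \eqref{eq:rec} we have $\bz_i\cdot\bx_{i+1}=1$. So \eqref{eq:pair} and \eqref{eq:polar} at the index $i+1$, together with \eqref{eq:z}, give $q_{i+1}|L(\bz_i)|\le e^{o(t_{i+1})}$. Therefore $|L(\bz_i)|\le e^{(-\alpha+o(1))t_{i+1}}$, and (i) holds.

For (ii), let $\varepsilon>0$ and let $\bz\in\Z^{m+1}$ satisfy
\[
|z_j|\le e^{(\sigma_j-\varepsilon)t_i}\quad(1\le j\le m),\qquad|L(\bz)|\le e^{-(\alpha+\varepsilon)t_i}.
\]
For large $i$ we then have $|\bz\cdot\bv_r(i)|<1$ for $0\le r\le m$. For $r\ge1$ this follows from \eqref{eq:polar}, as the coordinate $0$ of $\bv_r(i)$ vanishes. For $\bv_0(i)=\bx_i$ it follows from \eqref{eq:pair}, \eqref{eq:P} and \eqref{eq:polar}. If $\bz$ is orthogonal to $V_{r-1}(i)$, then $\bz\cdot\bv_r(i)=\bz\cdot\bx_{i-r}$ is an integer, hence zero. By induction $\bz$ is orthogonal to $V_m(i)=\R^{m+1}$, so $\bz=\mathbf0$. Lemma~\ref{crit} yields $\widehat w(\bxi)=\alpha$ and $w(\bxi)=\beta$.\qed

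\section{Proof of Theorem~\ref{thm3}}

\subsection{The inequalities}

Let $A_k$ consist of the first $k$ rows of $A$, with weights $\sigma_1/\Sigma_k,\ldots,\sigma_k/\Sigma_k$. Dropping inequalities from \eqref{eq:sys} shows $\omega(A_k)\ge\Sigma_k\,\omega(A)$. Padding integer vectors with zeros shows $\omega(A^T)\ge\Sigma_k\,\omega(A_k^T)$. We apply \eqref{eq:german} to $A_k$. Its right hand side is increasing in the exponent, so
\[
\omega(A^T)\ge\Sigma_k\cdot\frac{\rho_n(1-\sigma_k/\Sigma_k)+\sigma_k\,\omega(A)}{\rho_n+(1-\rho_n)\sigma_k\,\omega(A)}=F_k(\omega(A)).
\]
The same argument applies to $A^T$. Hence \eqref{eq:trans} is necessary. For later use we note that
\[
F_k(\gamma)=\Sigma_k+\frac{\Sigma_k\gamma-1}{\sigma_k^{-1}+(\rho_n^{-1}-1)\gamma},
\]
which implies
\begin{equation}\label{eq:Fbd}
1\le F(\gamma)\le\gamma,\qquad\gamma\ge1.
\end{equation}

\subsection{Construction of the matrix}

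Let $\T=\R/\Z$. We work on $\T^{m\times n}$ with Lebesgue measure $\vol$. For an integer $s\ge1$, let $E_s(\gamma)$ be the set of $A$ for which \eqref{eq:sys} is solvable with $t=s$. Let $E_s^*(\gamma)$ be the corresponding set for $A^T$. These sets are closed and their boundaries are null. In the definition of $\omega(A)$ we may restrict to integers $t$.

The next lemma allows us to impose one good approximation without creating unwanted ones. It is essential that its constants do not depend on $t$.

\begin{lemma}\label{meas}
Let $1\le\gamma<\eta<\infty$ and $F(\gamma)<\eta^*<\infty$. There are constants $C,c>0$ and, for all large integers $t$, absolutely continuous probability measures $\mu_t$ on $\T^{m\times n}$ such that
\begin{itemize}
\item[(a)] $\mu_t\to\vol$ weakly as $t\to\infty$,
\item[(b)] $\mu_t(E_t(\gamma))=1$,
\item[(c)] $\mu_t(E_s(\eta)\cup E_s^*(\eta^*))\le Ce^{-cs}$ for all integers $s\ge1$.
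\end{itemize}
\end{lemma}

We first deduce the theorem. Assume \eqref{eq:trans}, and for $\nu\ge1$ put
\[
\gamma_\nu=\min\{\omega,\nu\},\qquad\gamma_\nu^*=\min\{\omega^*,\nu\},\qquad Z_\nu(s)=E_s(\gamma_\nu+1/\nu)\cup E_s^*(\gamma_\nu^*+1/\nu).
\]
By monotonicity and \eqref{eq:Fbd} we have $F(\gamma_\nu)\le\gamma_\nu^*$, and likewise $F^*(\gamma_\nu^*)\le\gamma_\nu$. Let $Y_\nu(t)=E_t(\gamma_\nu)$ for odd $\nu$ and $Y_\nu(t)=E_t^*(\gamma_\nu^*)$ for even $\nu$. We apply Lemma~\ref{meas}, in its transposed form when $\nu$ is even. This gives absolutely continuous measures $\mu_{\nu,t}$, tending weakly to $\vol$ as $t\to\infty$, with
\[
\mu_{\nu,t}(Y_\nu(t))=1,\qquad\mu_{\nu,t}\Big(\bigcup_{s\ge N}Z_\nu(s)\Big)\le\phi_\nu(N).
\]
Here $\phi_\nu(N)$ does not depend on $t$ and tends to $0$ as $N\to\infty$. Finally enumerate the non-zero integer polynomials in $mn$ variables. Let $X_\nu\subseteq\T^{m\times n}$ be the image of the set of zeros in $[0,1]^{mn}$ of the $\nu$-th one. It is a closed null set.

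We construct open sets $U_\nu$ and integers $N_\nu$ with $\phi_\nu(N_\nu)<\vol(U_\nu)$. Start with $U_1=\T^{m\times n}$ and $N_1$ large. Suppose $U_\nu,N_\nu$ are given. Since $U_\nu$ is open, $\liminf_t\mu_{\nu,t}(U_\nu)\ge\vol(U_\nu)$. So for some $t_\nu\ge\nu$ the set
\[
\big(U_\nu\cap Y_\nu(t_\nu)\big)\setminus\bigcup_{s\ge N_\nu}Z_\nu(s)
\]
has positive $\mu_{\nu,t_\nu}$-measure, and hence Lebesgue measure $\vartheta>0$. Choose $N_{\nu+1}>N_\nu$ with $\phi_{\nu+1}(N_{\nu+1})<\vartheta/2$. The set
\[
\big(U_\nu\cap\operatorname{int}Y_\nu(t_\nu)\big)\setminus\Big(X_\nu\cup\bigcup_{N_\nu\le s<N_{\nu+1}}Z_\nu(s)\Big)
\]
is open and has measure at least $\vartheta$. So it contains the closure of an open set $U_{\nu+1}$ with $\vol(U_{\nu+1})>\vartheta/2$. This completes the step.

By compactness some $A$ lies in all $U_\nu$. Since $A\in Y_\nu(t_\nu)$ for all $\nu$, we have $\omega(A)\ge\omega$ and $\omega(A^T)\ge\omega^*$. Since $A\notin Z_\nu(s)$ for $N_\nu\le s<N_{\nu+1}$, the reverse inequalities hold too. As $A$ avoids every $X_\nu$, its representative in $[0,1)^{mn}$ has algebraically independent entries. It remains to prove the lemma.

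\subsection{Proof of Lemma~\ref{meas}}

All implied constants are independent of $s$ and $t$. We will repeatedly use the following fact.
\begin{itemize}
\item[$(\dagger)$] A random variable that is uniform on a real interval of length $b$ has density at most $1+1/b$ when reduced modulo $1$.
\end{itemize}

\emph{The measures.} For large $t$ choose distinct primes $q_j\in[e^{\rho_jt}/2,e^{\rho_jt}]$, and put
\[
\bq=(q_1,\ldots,q_n),\qquad\epsilon_k=e^{-\gamma\sigma_kt},\qquad\Gamma=\{\ba\in\T^n:\bq\cdot\ba=0\}.
\]
If $n\ge2$, then $\bq$ is primitive and $\Gamma$ is a subtorus. If $n=1$, then $\Gamma$ is cyclic of prime order $q=q_1$.

Choose the rows $\ba_1,\ldots,\ba_m$ of $A$ independently as follows. First take $\theta_k$ uniformly in $[\epsilon_k/2,\epsilon_k]$, then take $\ba_k$ uniformly on the coset $\{\bq\cdot\ba=\theta_k\}$ of $\Gamma$. The law $\mu_t'$ of $A$ is absolutely continuous. For $n\ge2$ let $\mu_t=\mu_t'$. For $n=1$ we have $\ba_k=(p_k+\theta_k)/q$ with $p_k$ uniform modulo $q$, and we obtain $\mu_t$ by conditioning on $p_k\not\equiv0$ for all $k$. In both cases $\mu_t\le2^m\mu_t'$, and the total variation of $\mu_t-\mu_t'$ tends to $0$.

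Claim (b) is clear. Under $\mu_t'$ the law of each row is $\Gamma$-invariant, so its Fourier coefficients vanish outside $\Z\bq$. Since $\bq$ tends to infinity with $t$, claim (a) follows.

\emph{The sets $E_s(\eta)$.} Let $\bq'\ne\mathbf0$ satisfy $H(\bq')\le s$, and put $\psi_k=e^{-\eta\sigma_ks}$. We claim that
\begin{equation}\label{eq:row}
\mu_t(\Vert\bq'\cdot\ba_k\Vert\le\psi_k)\ll\psi_k,\qquad1\le k\le m.
\end{equation}

Case 1: $\bq'$ and $\bq$ are linearly independent. Under Lebesgue measure $(\bq\cdot\ba,\bq'\cdot\ba)$ is uniform on $\T^2$. Hence $\bq'\cdot\ba_k$ is uniform on $\T$.

Case 2: $\bq'=h\bq$ with $h\in\Z$. Then $\bq'\cdot\ba_k=h\theta_k$. Moreover $s\ge t-O(1)$, so $\psi_k<\epsilon_k/2$ for large $t$. If $|h|\epsilon_k\le1/2$, the event in \eqref{eq:row} is empty. Otherwise $(\dagger)$ applies with $b>1/4$.

Case 3: $n=1$ and $q\nmid q'$. Then $q'p_k$ is uniform among the non-zero residues modulo $q$ and independent of $\theta_k$. So the probability in \eqref{eq:row} is at most $(q-1)^{-1}$ times the expected number of integers $h\ne0$ with $|h+q'\theta_k|\le q\psi_k$. This expectation is $\ll q\psi_k$. That is obvious if $q\psi_k\ge1/2$. Otherwise there is at most one such $h$, there is none unless $|q'|\epsilon_k>1/2$, and in that case $(\dagger)$ applies with $b>1/4$.

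The three cases cover all $\bq'$. The rows are independent and there are $\ll e^s$ vectors $\bq'$, so
\begin{equation}\label{eq:primal}
\mu_t(E_s(\eta))\ll e^{(1-\eta)s}.
\end{equation}

\emph{The sets $E_s^*(\eta^*)$.} Here we may work with $\mu_t'$. For $\by\in\Z^m\setminus\{\mathbf0\}$ put
\[
B_j=e^{-\eta^*\rho_js},\qquad R=q_nB_n,\qquad r(\by)=\max_k|y_k|\epsilon_k.
\]
Let $\chi(\by)=q$ if $n=1$ and $\by\in q\Z^m$, and let $\chi(\by)=1$ otherwise. Let $\Pi(\by)$ be the probability that $\Vert(A^T\by)_j\Vert\le B_j$ for all $j$. We claim that
\begin{equation}\label{eq:Pi}
\Pi(\by)\ll e^{-\eta^*s}\Big(1+\frac{\chi(\by)}{\max\{r(\by),R\}}\Big).
\end{equation}

First let $\chi(\by)=1$. Then multiplication by some $y_k$ maps $\Gamma$ onto itself. So, given $\bth=(\theta_1,\ldots,\theta_m)$, the point $A^T\by=\sum y_k\ba_k$ is uniform on the coset $\{\bq\cdot\ba=\by\cdot\bth\}$. One of the independent summands of $\by\cdot\bth$ is uniform on an interval of length $r(\by)/2$. By $(\dagger)$, the density of $\by\cdot\bth$ on $\T$, and hence that of $A^T\by$ on $\T^n$, is $\ll1+1/r(\by)$. This gives
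\[
\Pi(\by)\ll B_1\cdots B_n(1+1/r(\by)).
\]
On the other hand, on each coset of $\Gamma$ the first $n-1$ coordinates are uniform on $\T^{n-1}$. Given these, the last one is uniform on a translate of $q_n^{-1}\Z/\Z$. This gives
\[
\Pi(\by)\ll B_1\cdots B_{n-1}(B_n+1/q_n)=B_1\cdots B_n(1+1/R).
\]
As $B_1\cdots B_n=e^{-\eta^*s}$, the two bounds prove \eqref{eq:Pi}.

If $\chi(\by)=q$, then $A^T\by=(\by/q)\cdot\bth$. By $(\dagger)$ we get $\Pi(\by)\ll B_1(1+q/r(\by))$. Also $\Pi(\by)\le1=B_1q/R$. So \eqref{eq:Pi} holds again.

We sum \eqref{eq:Pi} over the non-zero $\by$ with $|y_k|\le e^{\sigma_ks}$ for all $k$. For an integer $l\ge0$, let $M_l$ be the number of those with $r(\by)\le e^{-l}$. They are the non-zero integer points of a box centered at the origin. In any such box, at most a proportion $1/q$ of the non-zero integer points lie in $q\Z^m$. So the sum of $\chi$ over these points is at most twice their number. Sorting the $\by$ by the size of $\max\{r(\by),R\}$, we find
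\begin{equation}\label{eq:dual}
\mu_t(E_s^*(\eta^*))\ll e^{-\eta^*s}\Big(e^s+\sum_{0\le l\le-\log R}e^lM_l\Big).
\end{equation}
The sum has $O(s)$ terms, and in each of them $l\le\rho_n(\eta^*s-t)+O(1)$.

Suppose $M_l\ne0$. The condition $r(\by)\le e^{-l}$ forces $y_j=0$ whenever $\gamma\sigma_jt<l$. So there is a largest index $k$ with $\gamma\sigma_kt\ge l$, and
\[
M_l\ll\exp\big(\Sigma_{k-1}s+\min\{\sigma_ks,\ \gamma\sigma_kt-l\}\big).
\]
Consequently
\[
e^lM_l\ll\exp\big(\Sigma_{k-1}s+\min\{(\sigma_k+\rho_n\eta^*)s-\rho_nt,\ \gamma\sigma_kt\}\big).
\]
We bound the minimum by the convex combination of its two entries in which $t$ cancels. This yields
\[
e^lM_l\ll e^{\zeta_ks},\qquad\zeta_k=\Sigma_{k-1}+\frac{\gamma\sigma_k(\sigma_k+\rho_n\eta^*)}{\gamma\sigma_k+\rho_n}.
\]
After clearing the denominator, the inequality $\zeta_k<\eta^*$ becomes
\[
\rho_n\Sigma_{k-1}+\sigma_k\Sigma_k\gamma<\eta^*\big(\rho_n+(1-\rho_n)\sigma_k\gamma\big),
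\]
which is our assumption $F_k(\gamma)<\eta^*$. Also $\eta^*>1$ by \eqref{eq:Fbd}. So the right hand side of \eqref{eq:dual} decays exponentially in $s$, uniformly in $t$. Together with \eqref{eq:primal} this proves (c), and completes the proof of Theorem~\ref{thm3}.\qed

\end{document}
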